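# Murphy's law for tangent cones of Schubert varieties: multiplicities depend on the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a universality theorem for tangent cones of type A Schubert varieties. Up to smooth morphisms, they contain a thickening of the normal cone of every affine scheme of finite type over $\mathbb Z$. It follows that for every prime $p$, some Schubert variety has larger multiplicity at the identity in characteristic $p$ than in characteristic $0$. It also follows that, over every field, these tangent cones can be non-reduced, can fail to be Cohen–Macaulay, and can have doubly exponential regularity. This disproves conjectures of Li–Yong and of Yong.

## 1. Introduction

Let $X_w\subset GL_n/B$ be a Schubert variety and let $e_v\in X_w$ be a torus-fixed point. Both are defined over $\mathbb Z$. Over a base $k$, which is $\mathbb Z$ or a field, let $C_{v,w}$ be the normal cone of $X_w$ along $e_v$, and put $C_w=C_{\mathrm{id},w}$. Over a field, $C_{v,w}$ is the tangent cone. Its Hilbert series is $H_{v,w}(q)/(1-q)^{\ell(w)}$, and $H_{v,w}(1)$ is the multiplicity.

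### Previous results

Computing these Hilbert functions and multiplicities is a long-standing problem; see [WY]. Lakshmibai and Weyman [LW] gave recursions for minuscule flag varieties. Combinatorial rules are known for ordinary [KR], Lagrangian [GR] and maximal orthogonal Grassmannians [RU]; see also [IN, GK]. Li and Yong [LY1, LY2] treated covexillary $w$, and their multiplicity rule was extended to the classical types in [AIJK]. None of these rules involves the characteristic.

For general $w$, Li and Yong noted that independence of the multiplicity from the characteristic was unknown [LY1, §1.1]. The following statements were conjectured over $\mathbb C$ and proved for covexillary $w$.

* The tangent cone has a reduced Cohen–Macaulay Gröbner degeneration [LY1, Conjecture 8.5]. In particular it is reduced and Cohen–Macaulay. The latter is called a folklore conjecture in [LY2] and is restated in [Y, §5], where it is reported as checked for $n\le7$.
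* Its Castelnuovo–Mumford regularity is at most $(\ell(w)-\ell(v)-1)/2$, and the maximal regularity for $S_n$ is $\Theta(n^2)$ [Y].
* $H_{v,w}$ has nonnegative coefficients [LY2, Conjecture 1.1].

### New results

For a closed subscheme $Y=V(J)$ of a smooth affine $k$-scheme $A=\operatorname{Spec}R$, put
$$D_r(Y,A)=\operatorname{Spec}R[s,J/s]/(s^r).$$
Thus $D_1$ is the normal cone, and $D_r$ is its $r$-th thickening in the deformation to the normal cone.

Write $X\preceq X'$ if there are a smooth surjection $T\to X$ and a smooth morphism $T\to X'$. This relation is transitive, and it implies that every singularity type of $X$ occurs on $X'$. Up to $\preceq$, the scheme $D_r(Y,A)$ does not depend on $A$ (Lemma 2.1). We write $D_r(Y)$ for it, and put $C(Y)=D_1(Y)$.

After adding variables, every affine scheme of finite type over $\mathbb Z$ can be presented by equations $z=ax+b$, where each of $z,a,x,b$ is a variable, $0$ or $1$. The *size* of such a presentation is the number of variables plus the number of equations.

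**Theorem A.** *Let $S$ have a presentation of size $\sigma\ge1$. There are $r>\sigma$, $n=O(\sigma^3)$ and $w\in S_n$ such that, over $k=\mathbb Z$ and over every field $k$,*
$$D_r(S_k)\preceq C_w .$$

Tangent cones of varieties are equidimensional, so $D_r(S_k)$ cannot be replaced by $S_k$.

**Theorem B.** *For every $M\ge2$ there is $w\in S_n$, with $n=O(\log^3M)$, such that for every prime $p\mid M$ the multiplicity of $X_w$ at $e_{\mathrm{id}}$ is strictly larger in characteristic $p$ than in characteristic $0$.*

So no characteristic-free rule for multiplicities or Hilbert functions, such as that of [RU], extends to all Schubert varieties. Moreover, the exceptional primes for $S_n$ can be exponential in $n^{1/3}$. This parallels Williamson's torsion explosion for intersection cohomology [W].

**Theorem C.** *Over every field the following hold.*

1. *The cones $C_w$ have irreducible components of arbitrarily large generic multiplicity.*
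2. *Some $C_w$ has an embedded component, and neither $C_w$ nor $(C_w)_{\rm red}$ is Cohen–Macaulay.*
3. *There is $c>0$ such that, for infinitely many $n$, some $C_w$ with $w\in S_n$ has regularity at least $2^{2^{cn^{1/3}}}$.*

**Theorem D.** *For infinitely many primes $p$, some $H_{\mathrm{id},w}$ has a negative coefficient in characteristic $p$.*

We do not decide nonnegativity over $\mathbb C$, and we make no attempt to minimize $n$. The results hold in all classical types, since $GL_n/B$ is a Schubert variety in the flag varieties of types $B_n$, $C_n$ and $D_n$.

Section 3 is the classical von Staudt construction underlying Mnëv's theorem and Murphy's law [Mn, La, V]. The lattice degenerations of Section 4 are in the spirit of [La]. Section 6 uses a graded form of the known relation between quiver varieties and slices [Ma], which we prove directly over $\mathbb Z$.

## 2. Preliminaries

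In Sections 2–7, $k$ is $\mathbb Z$ or a field, and all combinatorial choices are independent of $k$. We use the standard facts that Schubert schemes are flat over $\mathbb Z$, and that their fibres are the Schubert varieties. These are integral, Cohen–Macaulay and cut out by minors [Ra, F].

**Lemma 2.1.** *If $Y\subset A$ and $Y'\subset A'$ are closed in smooth affine $k$-schemes and $Y\preceq Y'$, then $D_r(Y,A)\preceq D_r(Y',A')$.*

*Proof.* Let $T$ realize $Y\preceq Y'$. We may work locally on $T$. By [EGA, 18.1.1], we can write $T=Y\times_A\tilde A$ with $\tilde A\to A$ smooth. The formation of $D_r$ commutes with flat base change, so $D_r(T,\tilde A)\to D_r(Y,A)$ is smooth. These maps are jointly surjective as we run through the charts of $T$. We obtain $\tilde A'$ in the same way.

It remains to show that $D_r(T,\tilde A\times\tilde A')$ is smooth and surjective over $D_r(T,\tilde A)$, and hence by symmetry over $D_r(T,\tilde A')$. After shrinking, choose an étale map $z:\tilde A'\to\mathbb A^m$. Choose $f:\tilde A\to\mathbb A^m$ agreeing with $z$ on $T$. The map $(a,a')\mapsto(a,z(a')-f(a))$ is étale, and $T$ is open and closed in the preimage of $T\times0$. Hence $D_r(T,\tilde A\times\tilde A')$ is étale and surjective over
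$$D_r(T\times 0,\tilde A\times\mathbb A^m)=D_r(T,\tilde A)\times\mathbb A^m. \qquad\square$$

## 3. Incidence schemes

Let $\Gamma$ be a finite bipartite graph whose vertices are called points and lines. Give each point $p$ coordinates $x_p,y_p$, and each line $\ell$ coordinates $a_\ell,b_\ell$. Let $I_\Gamma$ be defined by
$$F_{p\ell}:=y_p-a_\ell x_p-b_\ell=0\qquad(p\ell\text{ an edge of }\Gamma).$$

**Lemma 3.1.** *If $S$ has a presentation of size $\sigma$, then $S_k\preceq I_\Gamma$ for a connected $\Gamma$ with $O(\sigma)$ edges and $r$ vertices, where $\sigma<r=O(\sigma)$.*

*Proof.* Work first in $\mathbb P^2$, and begin with four points. Where they are in general position, a unique element of $PGL_3$ moves them to $(0,0)$, $(1,1)$ and the points at infinity of the two axes.

Adjoin the diagonal and the line at infinity. For each variable $x$, adjoin a point incident to the diagonal; where it is finite, write it as $(x,x)$. For each variable or constant $x$, adjoin the lines $X=x$ and $Y=x$.

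For each equation $z=ax+b$, adjoin in turn:

* the point $(1,a)$, the line joining it to $(0,0)$, and the point at infinity of that line;
* the point $(0,b)$, and the line $Y=aX+b$ joining it to that point at infinity;
* the point $(x,z)$, which is also required to lie on $Y=aX+b$.

Apart from the four initial points and the variable points, each vertex is introduced as a new vertex. It is the join or meet of two earlier ones that are distinct in every fibre, so it is determined scheme-theoretically by those two incidences. Hence the projective incidence scheme has an open subscheme isomorphic to $PGL_3\times S_k$.

A general projective transformation makes all points finite and all lines of the form $Y=aX+b$. So the intersection of this open subscheme with the chart $I_\Gamma$ still surjects onto $S_k$. $\square$

## 4. From incidence schemes to chain schemes

Fix $m$ and a list of pairs $1\le i_\tau<j_\tau\le m$, for $\tau=1,\dots,N$, ordered so that $1=i_1\le\dots\le i_N$. We call the pairs *tests*, and allow repetitions. Take generic $3\times3$ matrices $A_1,\dots,A_{m-1}$, generic vectors $u_\tau\in k^3$, and generic scalars $\eta_\tau$. The associated *chain scheme* $Y$ is defined by
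$$\eta_\tau w_\tau=0,\qquad w_\tau:=A_{j_\tau-1}\cdots A_{i_\tau}u_\tau\qquad(1\le\tau\le N).$$

**Proposition 4.1.** *If $\Gamma$ is connected with $r$ vertices, then $D_r(I_\Gamma)\preceq C(Y)$ for a chain scheme with $m=2r+1$ and $N=4r+2\,\#\{\text{edges}\}$.*

*Proof.* Number the vertices $1,\dots,r$, with the points first. Write the chain of matrices $A_i$ as
$$V_0\xrightarrow{B_1}L_1\xrightarrow{C_1}V_1\xrightarrow{B_2}\cdots\xrightarrow{B_r}L_r\xrightarrow{C_r}V_r .$$
For each vertex $e$, take four *frame tests* from $V_0$ to $V_e$. For each edge $p\ell$, take two *edge tests* from $L_p$ to $L_\ell$. Put
$$\mathcal R=k[B,C,u,\eta][t,\ \eta_\tau w_\tau/t],\qquad \mathcal D=k[x,y,a,b][s,\ F_{p\ell}/s].$$
Then $C(Y)=\operatorname{Spec}\mathcal R/(t)$ and $D_r(I_\Gamma)=\operatorname{Spec}\mathcal D/(s^r)$.

We construct a smooth surjection $T\to\operatorname{Spec}\mathcal D$ and an étale map $T\to\operatorname{Spec}\mathcal R$ under which $t$ becomes a unit times $s^r$. This proves the proposition. The idea is to make $L_e$ the lattice of vectors that lie, modulo $s$, in the subspace representing $e$.

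*Step 1: the scheme $T$.* Use $2\times2$ block matrices, with block sizes $(1,2)$ when $e$ is a point and $(2,1)$ when $e$ is a line. Put $X_p=(x_p,y_p)^{\mathsf T}$ and $X_\ell=(b_\ell,a_\ell)$. Adjoin the following independent variables to $\mathcal D$:

* units $\sigma_2,\dots,\sigma_r$, where we set $\sigma_1=1$ and $s_e=\sigma_es$;
* for each $e$, an invertible block upper triangular matrix $\gamma_e$ (7 variables);
* for each $e$, an invertible matrix $h_e$ with $(1,1)$ entry $1$ (8 variables), where we set $h_0=1$;
* the vectors $u_\tau$ of the frame tests, with all $3\times3$ minors of each quadruple inverted;
* for each edge test, a unit $\lambda_\tau$ and scalars $\mu_\tau,\nu_\tau$;
* units $\varepsilon,\varepsilon_1,\dots,\varepsilon_N$.

For the two tests $\tau,\tau'$ of an edge $p\ell$, also invert
$$\Delta_{p\ell}=(\nu_\tau-\nu_{\tau'})-a_\ell(\mu_\tau-\mu_{\tau'}).$$
The resulting integral affine scheme $T$ is open in an affine space over $\mathcal D$ and meets every fibre. Its function field has transcendence degree
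$$(2r+1)+(r-1)+15r+3N+(N+1)=18r+4N+1$$
over $\operatorname{Frac}k$. This equals the transcendence degree of $\mathcal R$.

*Step 2: the map.* Set
$$B_e=\gamma_e\begin{pmatrix}s_e&0\\-X_e&1\end{pmatrix}h_{e-1}^{-1},\qquad 
C_e=h_e\begin{pmatrix}1&0\\X_e&s_e\end{pmatrix}\gamma_e^{-1}.$$
Then $C_eB_e=s_eh_eh_{e-1}^{-1}$. For a frame test ending at $V_e$ we get
$$w_\tau=s_1\cdots s_e\,h_eu_\tau,$$
and we put $n_\tau=e$.

For an edge test of $p\ell$, set $u_\tau=\lambda_\tau\gamma_p(1,\mu_\tau,\nu_\tau)^{\mathsf T}$. Multiplying out gives
$$w_\tau=\lambda_\tau\, s_{p+1}\cdots s_\ell\;\gamma_\ell\,(1,\ x_p+s_p\mu_\tau,\ \kappa_\tau)^{\mathsf T},\qquad
\kappa_\tau=\frac{F_{p\ell}+s_p(\nu_\tau-a_\ell\mu_\tau)}{s_\ell},$$
and we put $n_\tau=\ell-p$.

In both cases $n_\tau\le r$, and $w_\tau/s^{n_\tau}$ is a nowhere vanishing vector of regular functions on $T$. Finally set
$$t=\varepsilon s^r,\qquad \eta_\tau=\varepsilon_\tau s^{r-n_\tau}.$$
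Then
$$\hat w_\tau:=\eta_\tau w_\tau/t=(\varepsilon_\tau/\varepsilon)\,w_\tau/s^{n_\tau}$$
is regular. So we have defined a morphism $\phi:T\to\operatorname{Spec}\mathcal R$.

*Step 3: $\phi$ is étale.* Fix $\xi\in T$, and let $O$ be the image of $\mathcal R_{\phi(\xi)}$ in $\mathcal O_{T,\xi}$. An element of $O$ that is a unit in $\mathcal O_{T,\xi}$ is a unit in $O$. The ring $O$ contains the entries of $B_e,C_e,u_\tau,\eta_\tau,\hat w_\tau$. We show that it contains all the coordinates of $T$.

For the four frame tests at $e$, both $(u_\tau)$ and $(\hat w_\tau)$ are projective frames over $O$. So some $h'\in GL_3(O)$ carries the first frame to the second. The matrix $h_e$ does the same, so $h'$ is a unit multiple of $h_e$. Comparing $(1,1)$ entries shows that $h_e$ has entries in $O$. The formula for $C_eB_e$ then gives $s_e\in O$.

Write $\gamma_e=\left(\begin{smallmatrix}\gamma'&\gamma''\\0&\gamma'''\end{smallmatrix}\right)$. The first block column of $h_e^{-1}C_e$ consists of $\gamma'^{-1}$ and $X_e\gamma'^{-1}$. The second block column of $B_eh_{e-1}$ consists of $\gamma''$ and $\gamma'''$. Hence $X_e$ and $\gamma_e$ have entries in $O$.

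For an edge test, $\gamma_p^{-1}u_\tau$ gives $\lambda_\tau,\mu_\tau,\nu_\tau\in O$. The ratio of the third to the first coordinate of $\gamma_\ell^{-1}\hat w_\tau$ gives $\kappa_\tau\in O$. For the two tests of an edge,
$$\kappa_\tau-\kappa_{\tau'}=(\sigma_p/\sigma_\ell)\,\Delta_{p\ell},$$
so $\sigma_p/\sigma_\ell\in O^\times$. Since $\Gamma$ is connected, every $\sigma_e$ lies in $O$. Therefore
$$F_{p\ell}/s=\sigma_\ell\kappa_\tau-\sigma_p(\nu_\tau-a_\ell\mu_\tau)\in O.$$

The vector $w_\tau/s^{n_\tau}$ now has entries in $O$, and one of them is a unit. So $\varepsilon_\tau/\varepsilon\in O$. For a frame test ending at $V_r$ we have $\varepsilon_\tau=\eta_\tau\in O$. Hence $\varepsilon$ and all $\varepsilon_\tau$ lie in $O$.

Thus $\phi$ is surjective on all local rings. Taking $\xi$ generic and comparing transcendence degrees shows that $\mathcal R\to k[T]$ is injective. So $\phi$ is an isomorphism on all local rings, and is étale. $\square$

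## 5. From chain schemes to commutative grids

Let $d:\mathbb Z^2\to\mathbb N$ have finite support, and put $E_z=k^{d_z}$. The *grid scheme* $Z_d$ parametrizes families of maps $x:E_z\to E_{z+e_1}$ and $y:E_z\to E_{z+e_2}$ with $xy=yx$. Here $e_1,e_2$ is the standard basis of $\mathbb Z^2$.

**Proposition 5.1.** *For every chain scheme $Y$ there is $d$ with $Y\preceq Z_d$ and $\sum d_z=O(m^2N)$.*

We pass through an intermediate scheme. A *chain* is a diagram $K_0\to K_1\to\dots\to K_m$ of free modules, and $K_l$ is its *level* $l$. A *zigzag scheme* parametrizes diagrams of chains and chain maps
$$K^0\leftarrow K^1\to K^2\leftarrow\cdots\to K^{2c}$$
on fixed underlying free modules. Proposition 5.1 follows from the next two lemmas.

**Lemma 5.2.** *We have $Y\preceq Z$ for a zigzag scheme $Z$ with $c=2N-1$ and all ranks at most $4$.*

*Proof.* Consider a point of $Y$ with values in any $k$-algebra. For a test $\tau$, write $i=i_\tau$ and $j=j_\tau$. Define the following chains, which are zero at all levels not mentioned:

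* $R^\tau$ is $k^3$ at the levels $\ge i$, with maps $A_i,\dots,A_{m-1}$;
* $K^\tau=\tilde K^\tau$ is $R^\tau$ extended by $k$ at level $i-1$, using the map $u_\tau$;
* $I^\tau$ is $k$ at the levels $i-1,\dots,j-1$, with identity maps;
* $P^\tau=K^\tau\oplus I^\tau$.

A chain map $I^\tau\to K^\tau$ is exactly a scalar $\eta$ at level $i-1$ satisfying $\eta w_\tau=0$. Let $\theta_\tau$ be the map given by $\eta_\tau$. Form the *standard diagram*
$$K^1\xleftarrow{\pi}P^1\xrightarrow{\tilde\pi}\tilde K^1\leftarrow R^2\to K^2\xleftarrow{\pi}P^2\xrightarrow{\tilde\pi}\tilde K^2\leftarrow R^3\to\cdots\xrightarrow{\tilde\pi}\tilde K^N,$$
where $\pi=(1,0)$, $\tilde\pi=(1,\theta_\tau)$, and the other maps are inclusions. Let $Z$ be the zigzag scheme with these ranks.

For an arbitrary point of $Z$, define a chain map $\rho:P^\tau\to I^\tau$ as follows: map forward to level $j-1$ and take the last coordinate. Let $Z^\circ\subset Z$ be the open subscheme on which

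* $(\pi,\rho):P^\tau\to K^\tau\oplus I^\tau$ and $(\tilde\pi,\rho):P^\tau\to\tilde K^\tau\oplus I^\tau$ are isomorphisms, and
* both maps out of each $R^\tau$ are isomorphisms at the levels $\ge i_\tau$.

We normalize a point of $Z^\circ$ from left to right. Keep the bases of $K^1$ and of the rank one level of each $K^\tau$. Use $(\pi,\rho)$ to identify $P^\tau$ with $K^\tau\oplus I^\tau$. Then $\tilde\pi=\psi\circ(1,\theta)$ for a unique isomorphism $\psi:K^\tau\to\tilde K^\tau$ and a unique chain map $\theta:I^\tau\to K^\tau$. Use $\psi$ to identify $\tilde K^\tau$ with $K^\tau$. Then transport bases to $R^{\tau+1}$ and to the levels $\ge i_{\tau+1}$ of $K^{\tau+1}$.

The result is a standard diagram. The changes of basis used are unique. They are arbitrary, except that the one at level $j_\tau-1$ of $P^\tau$ preserves the last coordinate. Hence $Z^\circ$ is the product of $Y$ with a smooth group scheme. $\square$

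**Lemma 5.3.** *For a zigzag scheme $Z$ with ranks at most $4$, there is $d$ with $Z\preceq Z_d$ and $\sum d_z=O(m^2c)$.*

*Proof.* Put $L=2m+3$ and
$$\Pi=\{(a,b)\in\mathbb Z^2:\ 0\le a+b\le2m+1,\ a\ge0,\ b\ge-cL\}.$$
Assign to $(a,b)$ the *level* $l=\lfloor(a+b)/2\rfloor$ and the *block* $q=\lfloor a/L\rfloor-\lfloor b/L\rfloor\in[0,2c]$. Let $d_{(a,b)}=\operatorname{rank}K^q_l$ on $\Pi$, and $d=0$ elsewhere. The set $\Pi$ is convex for the product order, so only unit squares contained in $\Pi$ impose equations.

On $\Pi$, the sum $\lfloor a/L\rfloor+\lfloor b/L\rfloor$ is $0$ for even $q$ and $-1$ for odd $q$. So an edge that changes block goes from an odd block to an adjacent even block, and no unit square meets more than two blocks.

The vertices with given $(l,q)$ form a nonempty staircase path. Consider the open subscheme of $Z_d$ on which all edges of these paths are invertible. It is the product of some general linear groups with the scheme $Z'$ on which these edges are identities. We claim that $Z'=Z$.

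Inside block $q$, the edges from level $l$ to level $l+1$ form a nonempty staircase. The squares inside the block say exactly that consecutive edges of this staircase carry the same map. Call this map $A^q_l$.

Between an odd block $q$ and an adjacent even block $q'$ there are $2m+1$ parallel edges. They start on the antidiagonals $a+b=0,1,\dots,2m$. Call their maps $f_0,g_0,f_1,\dots,g_{m-1},f_m$. The squares between consecutive edges say
$$A^{q'}_lf_l=g_l=f_{l+1}A^q_l .$$
So the $g_l$ are determined, and $(f_l)$ is an arbitrary chain map $K^q\to K^{q'}$. These are all the equations, so $Z'=Z$. $\square$

## 6. From commutative grids to Schubert varieties

**Proposition 6.1.** *Let $n=2\sum d_z$. There are $v\le w$ in $S_n$ with $C(Z_d)\preceq C_{v,w}$.*

*Proof.* Write $\mathbf 1=(1,1)$, and order $\mathbb Z^2$ coordinatewise.

*Step 1: a slice.* Put $W_p=E_p\oplus E_{p-\mathbf 1}$, so that $\bigoplus_pW_p=k^n$. Consider the partial flags
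$$G_a=\bigoplus_{p_1\le a}W_p,\qquad F_b=\bigoplus_{p_2\le b}W_p .$$
Let $U$ be the group of block matrices $g=1+X$ in which $X_{qp}:W_p\to W_q$ vanishes unless $q\ge p+\mathbf 1$. Define $U'$ in the same way, using the condition $q_1>p_1$, $q_2\le p_2$. The map $(g',g)\mapsto g'gG$ identifies $U'\times U$ with the big cell around $G$ in its partial flag variety. The group $U'$ stabilizes $F$.

For $z=(a,b)$, call an index $p$ *middle* if $p_1\le a$ and $p_2>b$. The matrix of $g:G_a\to k^n/F_b$ contains a unipotent square block indexed by the middle indices. Let $M_z$ be its Schur complement. The columns of $M_z$ are indexed by $p\le z$ and its rows by $q\ge z+\mathbf 1$. Its blocks are
$$(M_z)_{qp}=X_{qp}-\sum_oX_{qo}X_{op}+\sum_{o,o'}X_{qo'}X_{o'o}X_{op}-\cdots,\tag{1}$$
where $o,o',\dots$ run over the middle indices. The ranks of all the $M_z$ determine the relative position of $gG$ and $F$.

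Let $\gamma_{z+\mathbf 1}$ be the component of $X_{z+\mathbf 1,z}$ from $E_z\subset W_z$ to $E_z\subset W_{z+\mathbf 1}$. By (1), it is a submatrix of $M_z$. Let $\Omega\subset U$ be the open set on which all the $\gamma_p$ are invertible. On $\Omega$ we have $\operatorname{rank}M_z\ge d_z$.

*Step 2: a parametrization.* Let $\mathcal A$ be the scheme of maps $x,y$ on the grid, not required to commute, together with
$$\alpha_p=(1,\ a_p):W_p\to E_p,\qquad \beta_p=\binom{c_p}{\gamma_p}:E_{p-\mathbf 1}\to W_p,\qquad\gamma_p\in GL(E_{p-\mathbf 1}),$$
subject to
$$xy-yx=\alpha_p\beta_p=c_p+a_p\gamma_p\quad\text{as maps }E_{p-\mathbf 1}\to E_p.\tag{2}$$
Solving for $c_p$ shows that $\mathcal A$ is open in the affine space with coordinates $x,y,a,\gamma$. Define $\phi:\mathcal A\to\Omega$ by
$$X_{qp}=\beta_q\,x^{q_1-p_1-1}y^{q_2-p_2-1}\alpha_p\qquad(q\ge p+\mathbf 1).\tag{3}$$

**Claim.** On points over any field, the image of $\phi$ is $\{g\in\Omega:\operatorname{rank}M_z=d_z\text{ for all }z\}$.

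First let $g$ be given by (3). For a vector $u=(u_p)$ put
$$\xi_z=\sum_{p\le z}x^{z_1-p_1}y^{z_2-p_2}\alpha_pu_p,\qquad \delta_q=\xi_q-y\xi_{q-e_2}.$$
Then $(gu)_q=u_q+\beta_q\xi_{q-\mathbf 1}$, and
$$\xi_q-x\xi_{q-e_1}-y\xi_{q-e_2}+yx\xi_{q-\mathbf 1}=\alpha_qu_q.$$
Together with (2), these give
$$\delta_q=x\delta_{q-e_1}+\alpha_q(gu)_q .\tag{4}$$

Fix $z=(a,b)$. The source of $M_z$ can be identified with the space of $u\in G_a$ such that $(gu)_q=0$ for all middle $q$. Then $M_z$ sends $u$ to $((gu)_q)_{q\ge z+\mathbf 1}$. For such $u$, equation (4) and induction on $q_1$ give $\delta_q=0$ for all middle $q$.

Suppose in addition that $\xi_z=0$. Then $\xi_{(a,b')}=0$ for all $b'\ge b$. Hence $\xi_{(a',b')}=x^{a'-a}\xi_{(a,b')}=0$ for all $a'\ge a$, and so $M_zu=0$. Thus $M_z$ factors through $E_z$, and its rank is $d_z$.

Conversely, let $g\in\Omega$ have $\operatorname{rank}M_z=d_z$ for all $z$. Each $M_z$ is then determined by the rows and columns passing through its invertible submatrix $\gamma_{z+\mathbf 1}$. We use this in four ways.

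(a) The block $X_{p+\mathbf 1,p}$ has rank $d_p$. So it factors uniquely as $\beta_{p+\mathbf 1}\alpha_p$, with $\alpha_p$ and $\beta_{p+\mathbf 1}$ of the required form.

(b) Let $q=p+\mathbf 1+e_i$. Formula (1) has no correction terms for this pair. The rank of $M_p$ shows that $X_{qp}$ kills $\ker\alpha_p$. The rank of $M_{p+e_i}$ shows that its image lies in $\operatorname{im}\beta_q$. So $X_{qp}=\beta_qx\alpha_p$ for $i=1$, and $X_{qp}=\beta_qy\alpha_p$ for $i=2$, for unique maps $x$ and $y$.

(c) Let $o=p+\mathbf 1$ and $q=o+\mathbf 1$. The index $o$ is middle for $z=p+e_1$, but not for $z=p+e_2$. The two rank conditions give
$$X_{qp}-X_{qo}X_{op}=\beta_q\,yx\,\alpha_p,\qquad X_{qp}=\beta_q\,xy\,\alpha_p .$$
Since $\beta_q$ is injective and $\alpha_p$ is surjective, (2) follows.

(d) If the coordinates of $q-p-\mathbf 1$ sum to at least $2$, choose $z$ with $p\le z\le q-\mathbf 1$ and $z\ne p,\,q-\mathbf 1$. The rank condition on $M_z$ and formula (1) express $X_{qp}$ through blocks $X_{q'p'}$ with smaller $q'-p'$.

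By (d), $g$ is determined by the blocks in (a) and (b). So it is the image of the point of $\mathcal A$ just constructed. This proves the claim.

The ranks $d_z$ therefore describe a relative position of flags, which is the same for all fields. Let $\mathcal X$ be the corresponding Schubert scheme with respect to $F$. It contains $G$, where all $M_z$ vanish. Its intersection with the big cell is $U'\times\mathcal N$, where $\mathcal N=\mathcal X\cap U$. So $\mathcal N$ is integral, and by the claim $\phi:\mathcal A\to\mathcal N$ is dominant.

*Step 3: the tangent cone.* The normal cone of $\mathcal N$ at $1$ is $\operatorname{Spec}\mathcal R/(t)$, where
$$\mathcal R=k[t,\ X_{qp}/t]\subset k[\mathcal A][t^{\pm1}].$$
Put $\gamma'=\gamma/t$ and $c'=c/t$. By (3), all $X_{qp}/t$ are polynomials in $x,y,a,c',\gamma'$. Conversely, $c'$ and $\gamma'$ have entries in $\mathcal R$. After inverting all $\det\gamma'_p$, the blocks in (a) and (b) also give $a$, $x$ and $y$.

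By (2), $c'_p=(xy-yx)/t-a_p\gamma'_p$. Therefore
$$\mathcal R[\det\gamma'^{-1}]=k[x,y]\big[t,\ (xy-yx)/t\big]\otimes_kk[a,\gamma',\det\gamma'^{-1}].$$
Setting $t=0$ shows that an open subscheme of the normal cone of $\mathcal N$ is smooth and surjective over $C(Z_d)$.

Finally, the preimage of $\mathcal X$ in the full flag variety is a Schubert scheme $X_w$. Near a coordinate flag $e_v$ refining $G$, it is the product of $\mathcal N$ with an affine space. $\square$

## 7. Moving to the identity, and proof of Theorem A

**Proposition 7.1.** *For $v\le w$ in $S_n$ there is $w'\in S_{3n}$ with $C_{v,w}\preceq C_{w'}$.*

*Proof.* Let $Y_v\subset Y_w\subset GL_n$ be the preimages of $X_v\subset X_w$, with $B$ upper triangular. For $g\in GL_{3n}$, let $y$ and $-y'$ be the lower left $n\times n$ blocks of $g$ and $g^{-1}$. The locally closed conditions $y\in Y_w$, $y'\in Y_v$ are invariant under left and right multiplication by upper triangular matrices.

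On the big cell at the identity, write
$$g=\begin{pmatrix}u_1&0&0\\P&u_2&0\\y&Q&u_3\end{pmatrix},\qquad\text{so that}\qquad u_3y'u_1=y-Qu_2^{-1}P,$$
with the $u_i$ lower unitriangular. On the open set where $Q,y,y'$ are invertible, the entries of $u_1,u_2,u_3,Q,y,y'$ are coordinates. There our conditions define the product of $Y_w\times Y_v$ with an open subset of an affine space. This product is integral, and flat over $\mathbb Z$. By invariance, its closure is a Schubert scheme $X_{w'}$.

Put $u_i=1+t\bar u_i$, $P=t\bar P$, $Q=t\bar Q$, $y=t\bar y$ and $y'=t\bar y'$. The extended Rees algebra of $X_{w'}$ at the identity is generated by $t,\bar u_i,\bar P,\bar Q,\bar y$. It contains the entries of $\bar y'$, and
$$(\bar y-\bar y')/t=\bar Qu_2^{-1}\bar P+(u_3\bar y'u_1-\bar y')/t .$$
The last term is a polynomial in $t,\bar u_i,\bar y'$. Also, $Y_w$ and $Y_v$ are invariant under scaling. So after inverting the determinants of $\bar Q,\bar y,\bar y'$, the algebra becomes
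$$k[Y_w\times Y_v]\big[t,(\bar y-\bar y')/t\big]\otimes_k k[\bar u_i,\bar Q,\det\bar Q^{-1}].$$
Hence $C'\preceq C_{w'}$, where $C'$ is the normal cone of the diagonal $Y_v\subset Y_w\times Y_v$.

The map $Y_w\times B\times B\to Y_w\times Y_v$ given by $(y,b,b')\mapsto(byb',bvb')$ is smooth. It pulls the diagonal back to $\{v\}\times B\times B$. The projection $Y_w\to X_w$ is locally a product with $B$. Thus $C_{v,w}\preceq C'$. $\square$

**Proof of Theorem A.** Lemmas 2.1 and 3.1 and Propositions 4.1, 5.1, 6.1 and 7.1 give
$$D_r(S_k)\preceq D_r(I_\Gamma)\preceq C(Y)\preceq C(Z_d)\preceq C_{v,w}\preceq C_{w'} .$$
Both $m$ and $N$ are $O(\sigma)$. So $w'\in S_n$ with $n=6\sum d_z=O(\sigma^3)$. $\square$

## 8. Consequences

We use one observation repeatedly. The component of $s$-degree $r-1$ in $R[s,J/s]/(s^r)$ is $s^{r-1}(R/J)$. So the coordinate ring of $S$ embeds, as an $R$-module, in that of $D_r(S)$.

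### 8.1. Proof of Theorem B

The scheme $S=\operatorname{Spec}\mathbb Z/M$ has a presentation of size $O(\log M)$, by binary expansion. Take $w$ from Theorem A, put $D=\ell(w)$, and let $p\mid M$.

The integer $M$ is nilpotent on $D_r(S)$. So $D_r(S)$, and hence $C_w$ over $\mathbb Z$, has a nonempty open subset lying entirely over $p$. Over $\mathbb Z$, the scheme $C_w$ is a Cartier divisor in an integral scheme of finite type and dimension $D+2$. All its components thus have dimension $D+1$. Therefore
$$\dim\big(C_w\otimes_{\mathbb Z}\mathbb F_p\big)=D+1.\tag{5}$$

Let $\mathcal O=\mathbb Z[X]_{(p)}$, a discrete valuation ring with infinite residue field. Let $A$ be the local ring of $X_w\otimes\mathcal O$ at the closed point of the identity section, and let $I$ be the prime ideal of that section. Then $A$ is a formally equidimensional domain of dimension $D+1$. The multiplicities to be compared are $e_p=e(A/pA)$ and $e_0=e(A_I)$.

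Choose $J=(f_1,\dots,f_D)\subset I$ whose image is a reduction of the maximal ideal of $A/pA$. Since $p$ is a nonzerodivisor, Lech's associativity formula [Le] gives
$$e_p=e\big((p)+J;A\big)=\sum_{\mathfrak q}e\big((p);A/\mathfrak q\big)\,e(JA_{\mathfrak q})\ \ge\ e(JA_I)\ \ge\ e_0 .$$
Here $\mathfrak q$ runs over the minimal primes of $J$. They all have height $D$, and $I$ is one of them.

Suppose that $e_p=e_0$. Then $\sqrt J=I$ and $e(JA_I)=e(IA_I)$. We now apply Böger's theorem [HS, §11.3]:

> In a formally equidimensional local ring, let $J\subset I\subset\sqrt J$, with $J$ generated by $\operatorname{ht}J$ elements. If $I$ and $J$ have equal multiplicities at every minimal prime of $J$, then $I$ is integral over $J$.

It follows that $\operatorname{gr}_I(A)/p$ is finite over a polynomial ring in $D$ variables over $\mathcal O/p$. This contradicts (5). Hence $e_p>e_0$. $\square$

### 8.2. Proof of Theorem C(1) and C(2)

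For $S=\mathbb A^\sigma$ we have $D_r(S_k)=\mathbb A^\sigma\times\operatorname{Spec}k[s]/(s^r)$, with $r>\sigma$. Smooth maps preserve generic multiplicities, which gives (1).

For (2), take $J=(x^4,x^3y,xy^3,y^4)\subset k[x,y]$ and $f=x^2y^2$. Then
$$f\notin J,\qquad (x,y)f\subset J,\qquad fJ\subset J^2.$$
So $s^{r-1}f$ is nonzero on the two-dimensional scheme $D_r$, and it is killed by the maximal ideal $(s,x,y,J/s)$. Thus $D_r$ has an embedded point.

The reduction of $D_r$ is $\operatorname{Spec}k[x^4,x^3y,xy^3,y^4]$, which is Macaulay's non-Cohen–Macaulay domain. Both properties pass to $C_w$ through the smooth maps of Theorem A. $\square$

### 8.3. Proof of Theorem C(3)

We use the theorem of Mayr and Meyer [MM, Lemmas 6 and 8]; see also [BM, Lemma 3.10].

> For each $m$, put $M=2^{2^m}$. There is a commutative monoid with $O(m)$ generators, among them $\mathsf S,\mathsf F,\mathsf C,\mathsf B$, and $O(m)$ relations of bounded length, with the following property. The words equivalent to $\mathsf{SC}$ that involve $\mathsf S$ or $\mathsf F$ are exactly $\mathsf{SC}$ and $\mathsf{FCB}^M$.

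Let $\Lambda$ be the monoid ring over $\mathbb Z$, modulo the ideal $(\mathsf{SC})$. It has a presentation of size $O(m)$. It has a basis consisting of the monoid elements not divisible by $\mathsf{SC}$.

In $\Lambda$ we have $\mathsf B^M\mathsf{FC}=0$. On the other hand, $\mathsf B^{M-1}\mathsf{FC}$ is a basis element. Indeed, an equivalence $\mathsf B^{M-1}\mathsf{FC}\equiv\mathsf{SC}u$ would give $\mathsf{SC}\equiv\mathsf{SCB}u$, contradicting the theorem.

Apply Theorem A to $S=\operatorname{Spec}\Lambda$. We obtain $w\in S_n$ with $n=O(m^3)$. Over any field, we also obtain an affine scheme $T$, smooth over $C_w=\operatorname{Spec}G$, and functions $b,f$ on $T$ with
$$b^Mf=0\ne b^{M-1}f .$$

Put
$$\lambda=\sum_{\mathfrak q\in\operatorname{Ass}G}\operatorname{length}H^0_{\mathfrak q}(G_{\mathfrak q}).$$
The module $G$ has a filtration with $\lambda$ steps, each of whose quotients embeds in some domain $G/\mathfrak q$. To construct it, take the $\mathfrak q$-power torsion for a maximal associated prime $\mathfrak q$, intersect it with a composition series of its localization, and repeat with the quotient.

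After pullback to $T$, each quotient embeds in a reduced ring. In a reduced ring, an element killed by a power of $b$ is killed by $b$. Hence $b^\lambda f=0$, and so $\lambda\ge M$.

Present $G$ as a quotient of a polynomial ring in $\nu=\binom n2$ variables, by an ideal of regularity $\rho$. The Bayer–Mumford bound on arithmetic degree [BM, §3] gives $\lambda\le(\nu+1)\rho^{\nu}$. Thus $\log_2\rho\ge2^m/\nu-1$. Since $n=O(m^3)$, the assertion follows. $\square$

### 8.4. Proof of Theorem D

Keep $\Lambda$ and $M$ as above, with $m$ large. We show that the Hilbert function can change at more primes than nonnegativity would allow.

*Step 1: many torsion primes.* Multiplication by $\mathsf B$ sends each basis element of $\Lambda$ to a basis element or to $0$. Among the basis elements killed by a power of $\mathsf B$, choose $g$ for which the least such exponent $K$ is maximal. It exists because $\Lambda$ is Noetherian, and $K\ge M$.

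Let $\chi$ be the coefficient functional of the basis element $\mathsf B^{K-1}g$. By maximality, $\chi(\mathsf B^K\Lambda)=0$. So
$$a\mapsto\sum_{i=0}^{K-1}\chi(\mathsf B^{K-1-i}a)\,\mathsf B^i$$
is a $\mathbb Z[\mathsf B]$-linear map $\Lambda\to\mathbb Z[\mathsf B]/(\mathsf B^K)$ sending $g$ to $1$. Thus $\mathbb Z[\mathsf B]/(\mathsf B^K)$ is a direct summand of $\Lambda$. It follows that
$$\Lambda'=\Lambda^{\otimes3}/(\mathsf B_3-\mathsf B_1-\mathsf B_2)$$
has $\mathbb Z[x,y]/(x^K,y^K,(x+y)^K)$ as a direct summand.

Let $p$ be a prime in $[K,4K/3]$. The forms $x^K,y^K,(x+y)^K$ have a syzygy of degree $p$ over $\mathbb F_p$, namely $(x+y)^p=x^p+y^p$.

They have no syzygy of that degree over $\mathbb Q$. To see this, set $y=1$ in a relation $ax^K+by^K=c(x+y)^K$ of degree $p$. The left side has at most $2(p-K+1)\le K$ terms and vanishes to order $K$ at $-1$. By a Vandermonde determinant it is zero, and then $a=b=c=0$.

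Hence $\Lambda'$ has $p$-torsion for every prime $p\in[K,4K/3]$.

Apply Theorem A to $\operatorname{Spec}\Lambda'$, obtaining $w\in S_n$ with $n=O(m^3)$. Let $R$ be the coordinate ring over $\mathbb Z$ of $X_w$ in the big cell, and let $I$ be the ideal of the identity. By flatness of the maps in Theorem A, $\operatorname{gr}_IR$ has $p$-torsion. So some $R/I^j$ has $p$-torsion.

Write $H^{(p)}$ for $H_{\mathrm{id},w}$ in characteristic $p$. We conclude that $H^{(p)}\ne H^{(0)}$ for every prime $p\in[K,4K/3]$.

*Step 2: the consequence of nonnegativity.* Suppose that $H^{(0)}$ and all these $H^{(p)}$ have nonnegative coefficients. Put $\nu=\binom n2$.

In every characteristic, the multiplicity $e=H(1)$ is at most $n^\nu$, by Bézout's theorem. A Cohen–Macaulay local ring satisfies $H'(1)\le\binom e2$ [KM]. So nonnegativity gives
$$\deg H\le H'(1)<E:=n^{2\nu}.$$
Hence, for each of our primes $p$, the dimensions of $(R/I^j)\otimes\mathbb F_p$ and $(R/I^j)\otimes\mathbb Q$ differ for some $j\le E$.

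These dimensions are the coranks, over $\mathbb F_p$ and over $\mathbb Q$, of a single integer matrix. Its columns are indexed by at most $E^\nu$ monomials. Its rows are truncated monomial multiples of the defining minors, so they have norm at most $n!$. Fix a nonzero minor of maximal size. By Hadamard's inequality it is at most $(n!)^{E^\nu}$ in absolute value, and it is divisible by every prime at which the rank drops. Summing over $j\le E$, we get
$$\sum_{p\in[K,4K/3]}\log p\ \le\ E^{\nu+1}\log n!\ \le\ \exp\big(m^{O(1)}\big).$$
By the prime number theorem, the left side is asymptotic to $K/3\ge2^{2^m}/3$. This is a contradiction for large $m$.

So for each large $m$, one of two things happens. Either $H^{(p)}$ has a negative coefficient for some $p\ge2^{2^m}$, or $H^{(0)}$ has one. In the second case, generic flatness of $\operatorname{gr}_IR$ gives $H^{(p)}=H^{(0)}$ for almost all $p$. In either case we obtain infinitely many primes. $\square$
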